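\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\adj}{adj}
\newcommand{\cC}{\mathcal C}
\newcommand{\ve}{\varepsilon}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\bh}{\mathbf h}
\newcommand{\bl}{\mathbf l}
\newcommand{\br}{\mathbf r}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}

\begin{document}
\title{Equal values of cubic forms and Hua's lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cC$ be an integral cubic form in $s$ variables, and let $M(P)$ count the
integral solutions of $\cC(\bx)=\cC(\by)$ with $\bx,\by\in[-P,P]^s$. We show that
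\[
M(P)\ll P^{2s-5/2+\ve}
\]
unless $\cC$ has a rational linear factor or is a form in two linear forms, in
which cases $M(P)\gg P^{2s-2}$. For $x_1^3+x_2^3+x_3^3$ we go further and prove that
\[
\int_0^1\Big|\sum_{|x|\le P}e(\alpha x^3)\Big|^6d\alpha\ll P^{27/8+\ve},
\]
which improves the exponent $7/2$ in Hua's lemma. We deduce power savings in the
asymptotic formul\ae\ for sums of eight cubes and for squarefree values of cubic forms.
\end{abstract}
\maketitle

\section{Introduction and Statement of Results}

\noindent The starting point of this paper is a mean value theorem which Kowalski
and Vaughan \cite{KV} proved in their study of squarefree values of polynomials.
Given an integral cubic form $\cC$ in $s$ variables, let $R(n)$ be the number of
$\bx\in\mathbb Z^s\cap[-P,P]^s$ with $\cC(\bx)=n$, and put
\[
M(P)=\sum_nR(n)^2 .
\]
Their Theorem 1.1 states that $M(P)\ll P^{2s-2+\ve}$ unless $\cC$ is a multiple of
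the cube of a linear form. This is also the exponent in Salberger's dimension
growth theorem \cite{Sa}.

There are two obstructions to a smaller exponent. If $\cC$ has a rational linear
factor, then $R(0)\gg P^{s-1}$. If $\cC$ is a form in two linear forms, then it is
invariant under translation by a lattice of rank $s-2$. In either case
$M(P)\gg P^{2s-2}$. Our first theorem shows that there are no other obstructions.

\begin{theorem}\label{t1}
Suppose that the integral cubic form $\cC$ is irreducible over $\mathbb Q$ and
cannot be written as a form in two linear forms. Then
\[
M(P)\ll P^{2s-5/2+\ve}.
\]
\end{theorem}

Nothing is assumed about the singularities of $\cC$, and $s=3$ is allowed. For forms
which split off a cube this bound is Corollary 1.2 of \cite{KV}. For forms with
enough variables and a small singular locus, savings of this kind come from the
circle method; see Heath-Brown \cite{HB83} and Browning \cite[\S4]{Br}.

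The most studied case is $x_1^3+x_2^3+x_3^3$, where the exponent $7/2$ was obtained
by Hua \cite{Hua} in 1938. As far as we know, the only unconditional improvements
have been in the factor $P^\ve$, through the work of Vaughan \cite{V86} and Boklan
\cite{Bo}. Smaller exponents are known when the variables are restricted to smooth
numbers (Vaughan \cite{V89}, Wooley \cite{Wo}). We reduce the exponent with no
restriction on the variables.

\begin{theorem}\label{t2}
We have
\[
\int_0^1\Big|\sum_{|x|\le P}e(\alpha x^3)\Big|^6d\alpha\ll P^{27/8+\ve}.
\]
\end{theorem}

By H\"older's inequality it follows that $M(P)\ll P^{2s-21/8+\ve}$ for every form
$a_1x_1^3+a_2x_2^3+a_3x_3^3+\cC^*(x_4,\ldots,x_s)$ with $a_1a_2a_3\ne0$.

Cauchy's inequality always gives $M(P)\gg P^{2s-3}$, and one would expect
$M(P)\ll P^{2s-3+\ve}$ in the situation of Theorem \ref{t1}. We do not prove this.
For three cubes it was obtained by Hooley \cite{Ho} and Heath-Brown \cite{HB98} under
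unproved hypotheses, including the Riemann hypothesis, for certain Hasse--Weil
$L$-functions.

We give two applications. In the asymptotic formula for eight cubes, due to
Vaughan \cite{V86}, the error terms of \cite{V86} and \cite{Bo} save a power of $\log n$.

\begin{corollary}\label{c1}
There is a $\delta>0$ such that the number of representations of $n$ as a sum of
eight positive cubes is
\[
\frac{\Gamma(4/3)^8}{\Gamma(8/3)}\mathfrak S(n)n^{5/3}+O(n^{5/3-\delta}),
\]
where $\mathfrak S(n)$ is the usual singular series.
\end{corollary}

\begin{corollary}\label{c2}
Let $\cC$ be as in Theorem \ref{t1}, let $\rho(d)$ be the number of its zeros modulo
$d$, and put $\mu(0)=0$. Then
\[
\sum_{\bx\in[-P,P]^s}\mu(|\cC(\bx)|)^2
=(2P)^s\prod_p\Big(1-\frac{\rho(p^2)}{p^{2s}}\Big)+O(P^{s-1/6+\ve}).
\]
\end{corollary}

The asymptotic relation for cubics is due to Lapkova and Xiao \cite{LX}. Theorem 1.4
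of \cite{KV} has the error term $O(P^{s-1/(8s-2)+\ve})$ for forms which split off a cube.

Both theorems are proved by passing to solutions with $\bx\equiv\by\pmod p$ for an
auxiliary prime $p$. This step is modelled on efficient differencing
\cite{V86,V89}, and is related to Heath-Brown's averaged van der Corput method
\cite{HB07}. With $\bx-\by=p\bh$ and $\bx+\by=\bu$, the equation is homogeneous and
quadratic in $(\bu,p)$. When $s=3$, summing over $p$ therefore amounts to counting
rational points on a projective quadric surface. We cover this surface by conics,
as do Browning and Heath-Brown \cite{BH18}. For Theorem \ref{t2} a positivity
argument reduces the cost of the diagonal solutions from $p^2P^3$ to $pP^{3+\ve}$. For
Theorem \ref{t1} we instead let $p$ depend on $\bx$, so that fewer conics are needed.

Throughout, $P$ is large, $p$ is prime, $e(z)=e^{2\pi iz}$ and $|\bx|=\max|x_i|$.
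Statements containing $\ve$ are asserted for every $\ve>0$, and its value may change
from line to line. Implicit constants may depend on $\cC$ and $\ve$.

\section{Lemmata}

\noindent We quote two results on quadratic equations. The first goes back to
Estermann, and is contained in \cite[Lemma 2.4 (i), (iii)]{KV}. The second is
\cite[Corollary 2]{BH05}.

\begin{lemma}\label{l1}
A non-singular integral binary quadratic form with coefficients of size at most
$P^{O(1)}$ takes any given non-zero value at $O(P^\ve)$ integer points of size at
most $P^{O(1)}$.
\end{lemma}

\begin{lemma}\label{l2}
Let $q$ be a ternary quadratic form whose matrix is integral with determinant
$\Delta\ne0$, and let $\Delta_0$ be the highest common factor of the $2\times2$ minors.
For $R_1,R_2,R_3\ge1$, the number of primitive zeros of $q$ with $|w_i|\le R_i$ is
\[
\ll\Big(1+(R_1R_2R_3)^{1/3}\Delta_0^{1/2}|\Delta|^{-1/3}\Big)d(|\Delta|).
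\]
\end{lemma}

Let $\mathsf A(\bh)$ be the matrix of second derivatives of $\cC$ at $\bh$. It is
linear in $\bh$. Put $Q_\bh(\bu)=\bu^T\mathsf A(\bh)\bu=2\bh\cdot\nabla\cC(\bu)$.
By Taylor's formula, $\cC(\bu+\bv)-\cC(\bu-\bv)=Q_\bv(\bu)+2\cC(\bv)$. Hence, when
$\bx-\by=p\bh$ and $\bx+\by=\bu$, the equation $\cC(\bx)=\cC(\by)$ is equivalent to
\begin{equation}\label{main}
Q_\bh(\bu)+2\cC(\bh)p^2=0.
\end{equation}
Call $\cC$ \emph{non-degenerate} if $\mathsf A(\bh)\ne0$ for all $\bh\ne\mathbf0$,
that is, if $\cC$ is not a form in fewer than $s$ linear forms. When $s=3$ we write
\[
A(\bh)=\det\mathsf A(\bh),\qquad B_\bc(\bh)=\bc^T\adj\mathsf A(\bh)\,\bc .
\]

\begin{lemma}\label{l3}
Let $\cC$ be an absolutely irreducible ternary cubic form. Then $A$ is non-zero and
coprime to $\cC$. If $\cC$ is rational, then one of the following holds.

\noindent (i) After an invertible rational substitution, $\cC=ax_1^3+\cC^*(x_2,x_3)$.

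\noindent (ii) The form $A$ is irreducible over $\mathbb Q$, and $B_\bc$ is a non-zero
form for every non-zero $\bc\in\mathbb Q^3$.
\end{lemma}

\begin{proof}
Over $\mathbb C$ we can put $\cC$ in the Weierstrass form $x^3+axz^2+bz^3-y^2z$. Then
\[
A=-8\big(3xy^2+z(3ax^2+9bxz-a^2z^2)\big),
\]
which gives the first assertion. When $a\ne0$, Eisenstein's criterion at $z$ shows
that $A$ is irreducible over $\mathbb C$.

Suppose that $A$ is reducible over $\mathbb Q$, so that $a=0$. We claim that there is
a rational $\bv$ such that $\cC(\bv)\ne0$ and $\mathsf A(\bv)$ has rank one. If $b=0$,
then exactly one projective point has these two properties, namely $y=z=0$, and so
it is rational. If $b\ne0$, then $\cC=L_1^3+L_2^3+L_3^3$ with independent linear
forms $L_i$, and $A$ is a multiple of $L_1L_2L_3$. We may suppose that $L_1$ and
$L_2L_3$ are multiples of rational forms, and then the point $L_2=L_3=0$ will serve.
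Now $\bv\cdot\nabla\cC=3\cC(\bv)L^2$ for a rational linear form $L$ with $L(\bv)=1$.
Thus $\cC-\cC(\bv)L^3$ is constant in the direction $\bv$, which gives (i).

Finally suppose that $B_\bc$ vanishes identically. In suitable rational coordinates
$\bc=(0,0,1)$, and the linear forms $m_{ij}$ which are the entries of $\mathsf A$
satisfy $m_{11}m_{22}=m_{12}^2$. These three are then multiples of a single form, and
a further rational substitution gives $m_{12}=m_{22}=0$. Hence $A=-m_{11}m_{23}^2$
is reducible.
\end{proof}

Let $\mathcal V$ be the cone of those $\bh\in\mathbb C^s$ for which either
$\mathsf A(\bh)$ has rank at most $1$, or it has rank $2$ and $\cC(\bh)=0$.

\begin{lemma}\label{l4}
Suppose that $s\ge3$ and that $\cC$ is absolutely irreducible and non-degenerate. Then
$\dim\mathcal V\le s-2$. Given $p\le P$ and a non-zero integral $\bh$ with $|\bh|\le P$,
the number of solutions of \eqref{main} with $|\bu|\le2P$ is $O(P^{s-1})$, and it is
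$O(P^{s-2+\ve})$ when $\bh\notin\mathcal V$.
\end{lemma}

\begin{proof}
By Bertini's theorem, $\cC$ is irreducible on some subspace of dimension $3$. By
Lemma \ref{l3} this contains a zero of $\cC$ at which $\mathsf A$ has rank at least $3$.
So the part of $\mathcal V$ on the irreducible hypersurface $\cC=0$ has dimension
at most $s-2$. At any other point of $\mathcal V$ we have $\mathsf A(\bh)=\bl\bl^T$
with $(\bl\cdot\bh)^2=6\cC(\bh)\ne0$. If two such points $\bh,\bh'$ are not
proportional, then by non-degeneracy nor are $\bl,\bl'$, and the identity
$\mathsf A(\bh)\bh'=\mathsf A(\bh')\bh$ gives $\bl\cdot\bh'=0$. Pairwise
non-proportional points of this kind are therefore linearly independent, and so
all such points lie on at most $s$ lines.

The bound $O(P^{s-1})$ holds because $Q_\bh\ne0$. When $\bh\notin\mathcal V$, a
unimodular substitution with bounded coefficients makes the leading $2\times2$ minor
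of $Q_\bh$ non-zero. On completing the square and clearing denominators,
\eqref{main} asserts that a non-singular binary form takes the value
$\Psi(u_3,\ldots,u_s)$, and the polynomial $\Psi$ is non-zero since
$\bh\notin\mathcal V$. Where $\Psi\ne0$ we use Lemma \ref{l1}. Each of the $O(P^{s-3})$
zeros of $\Psi$ gives $O(P)$ solutions.
\end{proof}

We come to the principal lemma. Let $s=3$, and let
\[
P^{1/4}\le D\le P^{3/8},\qquad H=P/D,\qquad 1\le K\le D .
\]
Denote by $\mathcal S$ the set of solutions $(\bh,\bu,p)$ of \eqref{main} with
\[
|\bh|\le2H,\qquad A(\bh)\ne0,\qquad|\bu|\le2P,\qquad D<p\le2D,
\]
and by $U(\bc)$ the number of these with $p\mid\bc\cdot\bu$ and
$\bu\not\equiv\mathbf0\pmod p$. When $K$ is an integer, the box principle applied to
the vectors in $[0,K]^3$ shows that
\begin{equation}\label{box}
\text{if $K^3\ge2D$, then $p\mid\bc\cdot\bu$ for some primitive $\bc$ with $|\bc|\le K$,}
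\end{equation}
for every $\bu\in\mathbb Z^3$ and $p\in(D,2D]$. A common factor of the $c_i$ can be
removed here because $K<p$.

\begin{lemma}\label{l5}
Let $\cC$ be an absolutely irreducible integral ternary cubic form, and let $\bc$ be
primitive with $|\bc|\le K$. Suppose that the form $B_\bc$ is non-zero, and that its
highest common factor with $A$ has degree $k\le1$. Then
\[
U(\bc)\ll P^\ve\big(KH^4+P^2H+PH^{(7+k)/3}K^{1/3}\big).
\]
\end{lemma}

\begin{proof}
Write $B=B_\bc=LB_1$ and $A=LA_1$, where $L$ is the highest common factor, taken to be
primitive and integral. There are $O(1)$ possibilities for $L$, so the coefficients of
$B_1$ are $O(K^2)$. After a fixed unimodular change of the coordinates of $\bh$ we may
suppose that the coefficient $a$ of $h_3^3$ in $A$ is non-zero. By Lemma \ref{l3} the
forms $A_1$ and $2\cC B_1$ are coprime. Their resultant $Z(h_1,h_2)$ with respect to
$h_3$ is therefore a non-zero polynomial, and it lies in the ideal which they
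generate in $\mathbb Z[\bh]$. When $B(\bh)\ne0$ put $g=g(\bh)=(A_1(\bh),B_1(\bh))$. Then
\[
g\mid Z(h_1,h_2),\qquad g\mid A(\bh),\qquad g\ll K^2H^{2-k}.
\]

\emph{Exceptional $\bh$.}
Fix $h_1,h_2$ with $Z\ne0$, and one of the $O(P^\ve)$ divisors $g$ of $Z$. Let $g'$ be
the least positive integer with $g\mid ag'^3$, so that $g'\gg g^{1/3}$. For a prime
$\ell\mid g$, factorise $A=a\prod_{i=1}^3(h_3-\theta_i)$ over $\overline{\mathbb Q}_\ell$.
If $g\mid A(\bh)$, then $v_\ell(h_3-\theta_i)\ge\frac13v_\ell(g/a)$ for some $i$. Hence
$h_3$ lies in one of at most $3^{\omega(g)}\ll P^\ve$ classes modulo $g'$.

Call $\bh$ exceptional if $B(\bh)Z(h_1,h_2)=0$, or if $A_1(\bh)\mid Z(h_1,h_2)$, or if
$h_3$ is within $g(\bh)'$ of a complex root of $A(h_1,h_2,\cdot)$. The first condition
holds for $O(H^2)$ vectors. When it fails, each of the others leaves $O(P^\ve)$ values of
$h_3$ for given $h_1,h_2$. By Lemma \ref{l4}, the exceptional $\bh$ contribute
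\[
\ll H^2DP^{1+\ve}=P^{2+\ve}H
\]
to $U(\bc)$. Moreover $|A(\bh)|^{1/3}$ is at least the distance from $h_3$ to the nearest
root. So the sum of $|A(\bh)|^{-1/3}$ over the remaining $h_3$ with $g(\bh)=g$ in one class
modulo $g'$ is $O((\log P)/g')$. Summing over all non-exceptional $\bh$, we obtain
\begin{equation}\label{hsum}
\sum_\bh g(\bh)^{1/2}|A(\bh)|^{-1/3}\ll P^\ve H^2(K^2H^{2-k})^{1/6}.
\end{equation}

\emph{The conics.}
Fix a non-exceptional $\bh$, and let $A,B,\cC$ stand for their values at $\bh$. We have
$\bc\cdot\bu=mp$ with $|m|\le6|\bc|H$. Let $\bb_1,\bb_2$ be a reduced basis for the integer
vectors orthogonal to $\bc$, so that $\bb_1\times\bb_2=\pm\bc$ and
$|\bb_1||\bb_2|\asymp|\bc|$. Given $m$, choose $\bb_3\in\mathbb Z^3$ with $\bc\cdot\bb_3=m$.
By subtracting multiples of $\bb_1$ and $\bb_2$ we can arrange that
$|\bb_3|\ll|m|/|\bc|+|\bc|\ll H$. Then
\[
\bu=w_1\bb_1+w_2\bb_2+p\bb_3,\qquad w_i\in\mathbb Z,\quad w_i\ll P/|\bb_i| .
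\]
Since $\bu\not\equiv\mathbf0\pmod p$, the triple $(w_1,w_2,p)$ is a primitive zero of
\[
q(\mathbf w)=Q_\bh(w_1\bb_1+w_2\bb_2+w_3\bb_3)+2\cC w_3^2,
\]
and this form does not depend on $p$. Its leading $2\times2$ minor is $B$, and as
$\det(\bb_1,\bb_2,\bb_3)=\pm m$, its determinant is
\[
\Delta=Am^2+2\cC B .
\]
If $\Delta$ were $0$, then $A_1(\bh)$ would divide $2\cC B_1(\bh)$, and hence $Z$. Thus
$\Delta\ne0$. Also $\Delta_0$ divides both $B$ and $\Delta$, so that
\[
\Delta_0\le(B,Am^2)\le(A,B)(B,m)^2\ll H^kg\,(B,m)^2 .
\]
Let $\pm\xi$ be the complex zeros of $\Delta$ as a polynomial in $m$, and let $\eta(m)$ be
the distance from $m$ to the nearer of them. Then $|\Delta|\ge|A|\eta(m)^2$. By Lemma
\ref{l2}, the number of pairs $(\bu,p)$ belonging to $m$ is
\begin{equation}\label{conic}
\ll P^\ve\Big(1+\Big(\frac{P^2D}{|\bc|}\Big)^{1/3}
\frac{H^{k/2}g^{1/2}}{|A|^{1/3}}\,\frac{(B,m)}{\eta(m)^{2/3}}\Big).
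\end{equation}
It is also $O(DP^\ve)$, since $B\Delta\ne0$ and so Lemma \ref{l1} applies for each $p$
after completing the square.

\emph{Summation.}
There are $O(P^\ve)$ possible values of $t=(B,m)$. For each of them there are $O(1)$
values of $m$ with $m=0$ or $\eta(m)<t$, and for these we use the bound $O(DP^\ve)$.
The other $m$ satisfy
\[
\sum_m t\,\eta(m)^{-2/3}\ll t\sum_{1\le i\ll|\bc|H/t}(it)^{-2/3}\ll(|\bc|H)^{1/3}.
\]
Since $D\le H$ and $DH=P$, it follows from \eqref{conic} that $\bh$ contributes
\[
\ll P^\ve\big(KH+PH^{k/2}g^{1/2}|A|^{-1/3}\big).
\]
The lemma now follows from \eqref{hsum}.
\end{proof}

\section{Proof of Theorem \ref{t2}}

\noindent Let $f(\alpha)=\sum_{|x|\le P}e(\alpha x^3)$ and $N=f(0)$. For a prime $p\le P$,
let $f_r(\alpha)$ be the part of this sum with $x\equiv r\pmod p$, and put
\[
G(\alpha)=\sum_{r=1}^p|f_r(\alpha)|^2=N+F(\alpha),\qquad
F(\alpha)=\sum_{\substack{|x|,|y|\le P,\ x\ne y\\ p\mid x-y}}e\big(\alpha(x^3-y^3)\big).
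\]
Thus $G\ge0$, $F$ is real, and both have period $1/p$. We have
$f_r(\alpha+j/p)=e(jr^3/p)f_r(\alpha)$, and a residue has at most three cube roots.
By orthogonality and Cauchy's inequality,
\begin{equation}\label{shift}
\sum_{j=1}^p|f(\alpha+j/p)|^2\le3pG(\alpha).
\end{equation}

Let $\mathfrak B$ be the set of $\alpha\in\mathbb R/\mathbb Z$ with $G(\alpha)>2N$. Outside
$\mathfrak B$ we have $|f|^2\le6pN$ by \eqref{shift}. Since $\int_0^1|f|^4\ll P^{2+\ve}$, the
complement of $\mathfrak B$ contributes $O(pP^{3+\ve})$ to the sixth moment. The set
$\mathfrak B$ is invariant under translation by $1/p$, so \eqref{shift} also gives
\[
\int_{\mathfrak B}|f|^6=\frac1p\int_{\mathfrak B}\sum_{j=1}^p|f(\alpha+j/p)|^6d\alpha
\le27p^2\int_{\mathfrak B}G^3 .
\]
On $\mathfrak B$ we have $G\le2F$, and $GF^2\ge0$ everywhere. Hence
\[
\int_{\mathfrak B}G^3\le4\int_0^1GF^2=4N\int_0^1F^2+4\int_0^1F^3 .
\]
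The sum $F$ has $O(P^2/p)$ terms, and by the divisor bound each frequency occurs
$O(P^\ve)$ times. Thus $\int_0^1F^2\ll P^{2+\ve}/p$, and
\begin{equation}\label{red}
\int_0^1|f|^6\ll pP^{3+\ve}+p^2T(p),\qquad T(p)=\int_0^1F^3 .
\end{equation}

Now take $\cC=x_1^3+x_2^3+x_3^3$ and
\[
D=P^{3/8},\qquad H=P^{5/8},\qquad K=\lceil(2D)^{1/3}\rceil\asymp P^{1/8}.
\]
Here
\[
A=216h_1h_2h_3,\qquad B_\bc=36(c_1^2h_2h_3+c_2^2h_1h_3+c_3^2h_1h_2).
\]
The integral $T(p)$ counts the solutions of $\cC(\bx)=\cC(\by)$ with $\bx-\by=p\bh$ and
$h_1h_2h_3\ne0$. Hence $\sum_{D<p\le2D}T(p)\le\card\mathcal S$. We shall show that
\begin{equation}\label{S}
\card\mathcal S\ll P^{3+\ve}.
\end{equation}

Consider first the solutions in which $p$ divides some $u_i$, say $u_3=pm$ with
$|m|\le2H$. Then \eqref{main} reads
\[
3h_1u_1^2+3h_2u_2^2=-p^2(3h_3m^2+h_1^3+h_2^3+h_3^3).
\]
By Lemma \ref{l1} there are $O(DH^4P^\ve)=O(P^{23/8+\ve})$ solutions in which the right
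side is non-zero. If it is zero, then $h_1^3+h_2^3=-h_3(3m^2+h_3^2)\ne0$. This leaves
$O(H^2P^\ve)$ choices for $(\bh,m)$, each with $O(DP)$ choices for $(p,u_1,u_2)$, and so
$O(P^{21/8+\ve})$ solutions.

By \eqref{box}, every other solution is counted by some $U(\bc)$ in which $\bc$ is
primitive, $|\bc|\le K$, and at most one $c_i$ is zero. Lemma \ref{l5} applies with $k=0$ to
the $O(K^3)$ vectors with no zero coordinate, and with $k=1$ to the $O(K^2)$ others.
The total is
\begin{align*}
&\ll P^\ve\big(K^4H^4+K^3P^2H+K^{10/3}PH^{7/3}+K^{7/3}PH^{8/3}\big)\\
&\ll P^\ve\big(P^3+P^3+P^{23/8}+P^{71/24}\big).
\end{align*}
This proves \eqref{S}. Hence some prime $p\in(D,2D]$ has $T(p)\ll P^{3+\ve}/D$, and
\eqref{red} gives $\int_0^1|f|^6\ll DP^{3+\ve}=P^{27/8+\ve}$.

\section{Proof of Theorem \ref{t1}}

\noindent The vectors $\bv$ with $\mathsf A(\bv)=0$ form a rational subspace. After a
unimodular substitution they correspond to variables which do not occur in $\cC$, and each
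such variable contributes a factor $O(P^2)$ to $M(P)$. So we may suppose that $\cC$ is
non-degenerate and $s\ge3$.

If $\cC$ is not absolutely irreducible, then it is a product of three conjugate linear
forms. Then $s=3$, and $\cC$ is a rational multiple of the norm of
$x_1\omega_1+x_2\omega_2+x_3\omega_3$, where the $\omega_i$ are linearly independent
integers of a cubic field. There are $O(P^\ve)$ ideals of a given norm $O(P^3)$, and by the
unit theorem each has $O((\log P)^2)$ generators whose conjugates are all $O(P)$. Thus
$R(n)\ll P^\ve$ and $M(P)\ll P^{3+\ve}$. From now on $\cC$ is absolutely irreducible.

\medskip
{\bf Case 1.} \emph{Suppose that $s\ge4$.}
By Lemma \ref{l4}, a general rational subspace of dimension $4$ meets $\mathcal V$ in
dimension at most $2$, and $\cC$ does not vanish identically on it. We may take this
subspace to be $x_5=\cdots=x_s=0$. Choose $p$ with $P^{1/2}<p\le2P^{1/2}$, and sort the
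$\bx$ according to the values of $x_5,\ldots,x_s$ and the residues of $x_1,\ldots,x_4$
modulo $p$. For given $n,x_5,\ldots,x_s$ the polynomial $\cC-n$ is a non-zero cubic modulo
$p$. So the solutions of $\cC(\bx)=n$ fall into $O(P^{s-4}p^3)$ classes. By Cauchy's
inequality, $M(P)$ is $O(P^{s-4}p^3)$ times the number of solutions of \eqref{main} with
$|\bu|\le2P$, $|\bh|\le2P^{1/2}$ and $h_5=\cdots=h_s=0$. There are $O(P^2)$ such $\bh$, of
which $O(P)$ lie in $\mathcal V$. On treating $\bh=\mathbf0$ trivially and the rest by Lemma
\ref{l4}, we find that
\[
M(P)\ll P^{s-4}p^3\big(P^s+P\cdot P^{s-1}+P^2\cdot P^{s-2+\ve}\big)\ll P^{2s-5/2+\ve}.
\]

\medskip
{\bf Case 2.} \emph{Suppose that $s=3$ and (i) of Lemma \ref{l3} holds.}
By non-degeneracy, $a\ne0$ and $\cC^*$ is not a multiple of a cube. For such forms the bound
$M(P)\ll P^{7/2+\ve}$ is, after clearing denominators, the case $s=k=3$ of
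\cite[Corollary 1.2]{KV}.

\medskip
{\bf Case 3.} \emph{Suppose that $s=3$ and (ii) of Lemma \ref{l3} holds.}
Now Lemma \ref{l5} applies with $k=0$ to every primitive $\bc$. For a set $\mathcal X$ of
integer points in $[-P,P]^3$, let $M(\mathcal X)$ count the pairs $\bx,\by\in\mathcal X$
with $\cC(\bx)=\cC(\by)$. By Cauchy's inequality it suffices to partition the box into
$O(\log P)$ sets with $M(\mathcal X)\ll P^{7/2+\ve}$.

The cone $\mathcal V$ is a finite union of lines, or just the origin. If $\bv$ is a non-zero
rational point of $\mathcal V$, then $Q_\bv$ has rank $1$ or $2$, so its rational zeros lie
on at most two rational planes. Let $\mathcal Z$ consist of $\mathbf0$ and the integer points
of the box on these finitely many planes. It has $O(P^2)$ elements, and $\cC$ takes each
value $O(P)$ times on it. Hence $M(\mathcal Z)\ll P^3$. The coefficient of $t$ in
$\cC(\bx+t\bv)$ is $\frac12Q_\bv(\bx)$. Consequently
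\begin{equation}\label{lines}
\card\{\by\in\mathbb Z^3:\bx-\by\in\mathcal V,\ \cC(\by)=\cC(\bx)\}\ll1
\end{equation}
for every integer point $\bx$ of the box outside $\mathcal Z$.

\emph{The choice of primes.}
Put $K_j=2^j$ and $D_j=P^{1/4}K_j^{1/2}$ for $0\le j\le J$, where $J$ is least with
$K_J^3\ge2D_J$. Then
\[
K_j\ll P^{1/10},\qquad D_j\ll P^{3/10},\qquad K_j^3\ll D_j .
\]
Fix $j$, and write $K=K_j$, $D=D_j$. For $D<p\le2D$ let $\Omega_p$ be the set of non-zero
$\br\in\mathbb F_p^3$ such that $\bc\cdot\br=0$ for some primitive $\bc$ with $|\bc|\le K$.
Since $2K^2<p$, the $\gg K^3$ pairs $\pm\bc$ define distinct planes modulo $p$. Any $l\le p$
distinct planes contain at least $l(p^2-1)-\binom l2(p-1)\gg lp^2$ non-zero points.
Therefore $\sigma_p=p^{-3}\card\Omega_p\gg K^3/D$, and
\[
\lambda_j=\sum_{D<p\le2D}\sigma_p\gg K^3/\log P .
\]
Let $W_j(\bx)$ be the number of $p\in(D,2D]$ for which $\bx$ reduces into $\Omega_p$. We use
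Tur\'an's variance argument. The proportion of the box which reduces into $\Omega_p$ is
$\sigma_p(1+O(D/P))$. For $p\ne p'$, the proportion which reduces into both $\Omega_p$ and
$\Omega_{p'}$ is $\sigma_p\sigma_{p'}(1+O(D^2/P))$. So the mean of $(W_j-\lambda_j)^2$ is
$O(\lambda_j+\lambda_j^2D^2/P)$, and
\begin{equation}\label{turan}
\card\{|\bx|\le P:W_j(\bx)<\lambda_j/2\}\ll P^3\big(\lambda_j^{-1}+D^2/P\big)
\ll P^{3+\ve}/K_j .
\end{equation}

When $j=J$, \eqref{box} shows that $\Omega_p$ contains every non-zero class. A non-zero $\bx$
in the box is divisible by at most three primes exceeding $P^{1/4}$, so it satisfies
$W_J(\bx)\ge\lambda_J/2$. We can therefore partition the points outside $\mathcal Z$ into sets
$\mathcal X_0,\ldots,\mathcal X_J$, by placing $\bx$ in $\mathcal X_j$ when $j$ is least with
$W_j(\bx)\ge\lambda_j/2$. By \eqref{turan} with $j-1$ in place of $j$, or trivially when $j=0$,
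\begin{equation}\label{size}
\card\mathcal X_j\ll P^{3+\ve}/K_j .
\end{equation}

\emph{The bound for $M(\mathcal X_j)$.}
Again fix $j$, and put $w=\lceil\lambda_j/2\rceil\gg K^3/\log P$. To each $\bx\in\mathcal X_j$
assign exactly $w$ of the primes counted by $W_j(\bx)$. Let $R_j(n)$ be the number of
$\bx\in\mathcal X_j$ with $\cC(\bx)=n$. Let $R_j(n;p,\br)$ be the number of these to which $p$
is assigned and which are congruent to $\br$ modulo $p$. Then
\[
wR_j(n)=\sum_{D<p\le2D}\ \sum_{\substack{\br\in\Omega_p\\ \cC(\br)\equiv n\ (\mathrm{mod}\ p)}}
R_j(n;p,\br).
\]
For large $p$ the form $\cC$ is irreducible modulo $p$, so each plane $\bc\cdot\br=0$ contains
at most $3p$ solutions of $\cC(\br)\equiv n$. The double sum thus has $O(K^3D^2)$ terms. By
Cauchy's inequality,
\begin{equation}\label{cs}
w^2M(\mathcal X_j)\ll K^3D^2Y,
\end{equation}
where $Y$ counts the triples $(\bx,\by,p)$ such that $\bx,\by\in\mathcal X_j$, $p$ is assigned
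to $\bx$, $\bx\equiv\by\pmod p$ and $\cC(\bx)=\cC(\by)$.

Write $\bx-\by=p\bh$ and $\bx+\by=\bu$. By \eqref{lines}, there are $O(w\card\mathcal X_j)$
triples with $\bh\in\mathcal V$. By Lemma \ref{l4}, there are
$O(H^2DP^{1+\ve})=O(P^{2+\ve}H)$ with $\bh\notin\mathcal V$ and $A(\bh)=0$. As
$\bu\equiv2\bx\pmod p$, each remaining triple is counted by some $U(\bc)$ with $|\bc|\le K$.
Here $H\gg P^{7/10}$, so both $P^2H$ and $PH^{7/3}$ are $O(H^4)$, and Lemma \ref{l5} gives
$U(\bc)\ll KH^4P^\ve$. Hence
\[
Y\ll w\card\mathcal X_j+K^4H^4P^\ve .
\]
Together with \eqref{size} and \eqref{cs} this yields
\[
M(\mathcal X_j)\ll P^\ve\Big(\frac{D^2P^3}K+\frac{KP^4}{D^2}\Big)\ll P^{7/2+\ve},
\]
because $D^2=KP^{1/2}$. The theorem follows.

\section{The proof of Corollary \ref{c1}}

\noindent Let $P=\lfloor n^{1/3}\rfloor$ and $f^+(\alpha)=\sum_{1\le x\le P}e(\alpha x^3)$. The
number of representations is $\int_0^1f^+(\alpha)^8e(-\alpha n)\,d\alpha$. Take the major arcs
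to be given by $|q\alpha-a|\le P/(6n)$ with $q\le P/6$ and $(a,q)=1$. By
\cite[Theorem 4.4]{V97} they contribute the stated main term, with an error
$O(n^{5/3-\delta})$ for some $\delta>0$. Elsewhere Weyl's inequality gives
$f^+(\alpha)\ll P^{3/4+\ve}$. By counting solutions, $\int_0^1|f^+|^6\le\int_0^1|f|^6$. So by
Theorem \ref{t2} the minor arcs contribute
\[
\ll P^{3/2+27/8+\ve}\ll n^{5/3-1/24+\ve}.
\]

\section{The proof of Corollary \ref{c2}}

\noindent We follow the plan of \cite[\S6]{KV}, with an additional range for $d$. The sum in
question is $\sum_d\mu(d)N_d$, where $N_d$ counts the $\bx$ in the box with $\cC(\bx)\ne0$ and
$d^2\mid\cC(\bx)$.

Since $\cC$ has no repeated factor, it has $O(p^{s-1})$ zeros modulo $p$, of which $O(p^{s-2})$
are singular. So, for squarefree $d$ and $t\mid d$, there are $O(d^{s-1+\ve}/t)$ zeros $\br$
modulo $d$ with $(d,\nabla\cC(\br))=t$. For each of them, the condition $d^2\mid\cC(\br+d\bv)$
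confines $\bv$ to at most one coset of a sublattice of $\mathbb Z^s$ of index $d/t$. By
Minkowski's second theorem such a coset has $O(X^st/d+X^{s-1})$ points in a cube of side
$X\ge1$. Hence
\[
\rho(d^2)\ll d^{2s-2+\ve},\qquad N_d\ll P^\ve(P^sd^{-2}+P^{s-1})\quad(d\le P).
\]
When $d\le P^{1/2}$, division into classes modulo $d^2$ and the bound $R(0)\ll P^{s-1}$ give
\[
N_d=(2P)^s\rho(d^2)d^{-2s}+O(P^{s-1+\ve}).
\]
It follows that, for $P^{1/2}\le T\le P$,
\[
\sum_{d\le T}\mu(d)N_d=(2P)^s\prod_p\Big(1-\frac{\rho(p^2)}{p^{2s}}\Big)+O(TP^{s-1+\ve}).
\]
There are $O(P^3/T)$ non-zero integers $n\ll P^3$ divisible by some $d^2$ with $d>T$, and each
has $O(P^\ve)$ such divisors. By Cauchy's inequality and Theorem \ref{t1},
\[
\sum_{d>T}N_d\ll P^\ve(P^3/T)^{1/2}M(P)^{1/2}\ll P^{s+1/4+\ve}T^{-1/2}.
\]
The choice $T=P^{5/6}$ completes the proof.

\end{document}
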